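\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Tzitz\'eica equation in thermal equilibrium]
{Long-time asymptotics of the Tzitz\'eica and affine Toda equations in thermal equilibrium}
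\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Tzitz\'eica equation on the line with rough, non-decaying initial data distributed according to the Gibbs measure. McKean and Vaninsky conjectured that nonlinear wave flows of this kind are ergodic, and McKean proved it for the sinh-Gordon equation. For the Tzitz\'eica equation, and for every real affine Toda field equation, we prove at every temperature that the flow is mixing of all orders and has absolutely continuous spectrum. Correlations of local observables are $\mathcal O(t^{-1/8+\epsilon})$ along every timelike ray. The proof uses the Lax pair to construct an exact solution of the linearized equation which acts as a Lorentz boost at low frequencies and has small divergence with respect to the Gibbs measure.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

The equation
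\begin{equation}\label{Tz}
u_{tt}-u_{xx}=e^{-2u}-e^{u}
\end{equation}
goes back to the work of Tzitz\'eica \cite{Tz} on the surfaces now called proper affine spheres. Its $3\times3$ Lax pair is due to Mikhailov \cite{Mik}. It is the member of type $A_2^{(2)}$ in the family of real affine Toda field equations \cite{MOP,DS},
\begin{equation}\label{Toda}
u_{tt}-u_{xx}+\nabla V(u)=0,\qquad V(u)=\sum_{i=0}^r\gamma_ie^{\alpha_i\cdot u},\qquad u(x,t)\in\R^r .
\end{equation}
This family also contains the sinh-Gordon equation and the periodic two-dimensional Toda lattices.

Huang, Wang and Zhu \cite{HWZ} derived the long-time asymptotics of \eqref{Tz} for Schwartz data without discrete spectrum, using a $3\times3$ Riemann--Hilbert problem. Tian and Tong \cite{TT} treated complex data with finitely many solitons. Both works rest on scattering theory and therefore concern data which approach a vacuum at infinity.

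At positive temperature the data are instead sampled from the Gibbs measure. They do not decay, the velocity is a white noise, and there are no scattering data. The long-time problem is then to decide whether the solution forgets its initial state. McKean and Vaninsky \cite{MV} proved invariance of the Gibbs measure for scalar wave equations with an odd restoring force, and conjectured that on the line the flow is always metrically transitive, that is, ergodic. McKean \cite{McK} confirmed this for the sinh-Gordon equation by means of a formula of Krichever. We know of no published proof of ergodicity for another nonlinear wave equation on the line, nor of mixing for the sinh-Gordon equation.

Several related results should be mentioned. Convergence to equilibrium is known for linear Klein--Gordon equations \cite{DKKS}. In very general extended systems ergodicity holds along almost every space-time ray \cite{Doy,AD}, but this gives no information on a prescribed ray such as the time axis. For the KdV equation, the white noise flow on the line was constructed in \cite{KMV} and has recently been shown to be mixing \cite{KdVmix}.

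In this paper we establish the McKean--Vaninsky conjecture for all equations \eqref{Toda}, of every rank and type, in a much stronger form. We obtain a polynomial rate of decay of correlations, mixing of all orders, and absolute continuity of the spectrum. The temperature is arbitrary, and nothing is assumed about the spectrum of the Lax operator.

The idea is as follows. A Lorentz boost of rapidity $s/t$ fixes the origin and moves the point $(x,t)=(0,t)$ by about $s$ in space. If so small a boost had little effect on the law of the data in $[-t,t]$, then a correlation at time $t$ could be replaced by its spatial average, which is small. However, a boost changes the quadratic variations of $\int(u_t\pm u_x)\,dx$, and so it produces a singular measure on every interval. Removing its high frequencies by hand destroys the symmetry, and Gronwall's inequality allows the resulting error to grow exponentially. We use instead an exact solution of the linearized equation, obtained by differentiating the Lax pair in the spectral parameter at $\lambda\approx t^{1/2}$. It acts like the boost on frequencies below $\lambda$ and has little effect on the higher ones. Our main estimate shows that its divergence is $\mathcal O(t^{3/4+\epsilon})$, whereas the displacement it produces is of order $t$.

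Symmetries of this type are known, as algebraic objects, under the names of master or additional symmetries \cite{Fuc,OS,FS}. Our diagonalization of the Lax pair is a convergent version of that of Drinfeld and Sokolov \cite{DS}, and the use of a large spectral parameter for rough data is inspired by Killip and Vi\c{s}an \cite{KV}. The deduction of multiple mixing and of spectral information from a shear follows a pattern familiar from horocycle flows \cite{Mar,FU}.

Section \ref{sec:main} states the results. Section \ref{sec:spec} contains the deterministic analysis of the Lax pair. The divergence estimate and the proofs of the theorems are in Section \ref{sec:long}. Basic properties of the Gibbs measure are proved in Appendix \ref{app}.

\section{\bf Main Results}\label{sec:main}

The following assumption is in force throughout.

\begin{assumption}\label{ass}
The vectors $\alpha_0,\dots,\alpha_r$ span $\R^r$, the matrix $(2\alpha_i\cdot\alpha_j/|\alpha_i|^2)$ is a generalized Cartan matrix of affine type, twisted or untwisted, and all $\gamma_i$ are positive.
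\end{assumption}

Equation \eqref{Tz} corresponds to $V(u)=e^u+\frac12e^{-2u}$. In general a linear combination of the $\alpha_i$ with positive coefficients vanishes, so
\begin{equation}\label{Vbounds}
V(\xi)\ge ce^{c|\xi|},\qquad V''(\xi)\ge ce^{-C|\xi|}I,\qquad |\nabla V|+|V''|\le CV .
\end{equation}

Fix an inverse temperature $\beta>0$. Let $\mathsf e_0$ be the lowest eigenvalue of $\mathsf H=-\frac1{2\beta}\nabla^2+\beta V$ on $L^2(\R^r)$, and $\Psi_0>0$ its normalized eigenfunction. The {\it Gibbs measure} $\mu$, formally proportional to $e^{-\beta H}$ with
\[
H=\int\Big(\tfrac12|u_t|^2+\tfrac12|u_x|^2+V(u)\Big)dx,
\]
is the following law of Cauchy data. The velocity $u_t$ is a white noise of variance $1/\beta$. The position $u$ is an independent stationary diffusion, whose restriction to $[0,s]$ has density
\begin{equation}\label{FK}
\exp\Big(\mathsf e_0s-\beta\int_0^sV(u)\,dx\Big)\Psi_0(u(0))\Psi_0(u(s))
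\end{equation}
with respect to Brownian motion of variance $1/\beta$ started from Lebesgue measure.

By a solution of \eqref{Toda} we mean a continuous function satisfying the d'Alembert--Duhamel formula. This makes sense whenever $u(\cdot,0)$ and a primitive of $u_t(\cdot,0)$ are continuous. Such solutions are unique, propagate with speed at most one, and depend smoothly on the data as long as they stay bounded.

\begin{proposition}\label{flow}
For $\mu$-almost all data the solution exists on $\R^2$, and its law is invariant under space-time translations.
\end{proposition}
\begin{proof}
The argument is standard \cite{MV,Bou}; see Appendix \ref{app}.
\end{proof}

Write $u(\varphi)=\iint u\cdot\varphi\,dx\,dt$ for $\varphi\in C_c^\infty(\R^2;\R^r)$. An {\it observable} is a random variable
\begin{equation}\label{obs}
A=\Phi\big(u(\varphi_1),\dots,u(\varphi_m)\big),
\end{equation}
where $\Phi$ is real and smooth and all its derivatives grow at most polynomially. We call $A$ {\it bounded} if $\Phi$ and all its derivatives are bounded. Bounded observables form an algebra which is dense in $L^2(\mu)$. For any function $A$ of the solution, $A_{x,t}$ denotes its value on $u(\cdot+x,\cdot+t)$.

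Our first theorem describes the correlations outside and inside the light cone.

\begin{theorem}\label{decay}
Let $\beta>0$, let $A,B$ be observables, and set
\[
\mathcal C(x,t)=\E_\mu[A_{x,t}B]-\E_\mu[A]\,\E_\mu[B].
\]
For each $\epsilon>0$ there are $C,c>0$ such that the following hold for $t\ge1$.

\noindent{\bf Sector I}: If $|x|\ge t$, then $|\mathcal C(x,t)|\le Ce^{-c(|x|-t)}$.

\noindent{\bf Sector II}: If $|x|<t$, then
\[
|\mathcal C(x,t)|\le C\,(1-|x|/t)^{-1/2}\,t^{-1/8+\epsilon}.
\]
If $A=u(\varphi_1)$ and $B=u(\varphi_2)$, then the decay is uniform across the light cone:
\[
\sup_{x\in\R}|\mathcal C(x,t)|\le Ct^{-1/8+\epsilon}.
\]
\end{theorem}
\begin{proof}
See Section \ref{pf1}.
\end{proof}

The second theorem concerns the time evolution as a dynamical system.

\begin{theorem}\label{mixing}
For every $\beta>0$ the flow of \eqref{Toda} has the following properties.
\begin{enumerate}[\rm(1)]
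\item It is mixing of all orders: for $A^0,\dots,A^m\in L^\infty(\mu)$,
\[
\E_\mu\prod_{j=0}^mA^j_{0,t_j}\longrightarrow\prod_{j=0}^m\E_\mu A^j\qquad\text{as }\ \min_{i\ne j}|t_i-t_j|\to\infty .
\]
\item The unitary group $A\mapsto A_{0,t}$ has purely absolutely continuous spectrum on the orthogonal complement of the constants in $L^2(\mu)$.
\end{enumerate}
\end{theorem}
\begin{proof}
See Section \ref{pf2}.
\end{proof}

\begin{corollary}
The flow is metrically transitive. Moreover, if the initial law $\mu'$ is absolutely continuous with respect to $\mu$, then $\E_{\mu'}A_{0,t}\to\E_\mu A$ as $t\to\infty$ for every $A\in L^\infty(\mu)$. This applies when any compactly supported datum in $H^1\times L^2$ is added to the thermal data.
\end{corollary}
\begin{proof}
Approximate $d\mu'/d\mu$ in $L^1$ by bounded functions and use mixing. The last assertion follows from \eqref{FK} and the Cameron--Martin theorem.
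\end{proof}

\begin{remark}
The exponent $1/8$ is not expected to be sharp. Generalized hydrodynamics predicts the rate $t^{-1}$ for typical even observables of the sinh-Gordon field \cite{BDWY}. The Lax pair is essential to our proof, which says nothing about non-integrable potentials.
\end{remark}

\section{\bf Spectral analysis}\label{sec:spec}

In this section $x$ lies on the circle $\T=\R/\ell\mathbb Z$, with $\ell\ge1$. Functions on $\T$ are identified with periodic functions on $\R$. Constants are independent of $\ell$ and of the spectral parameter.

\subsection{Lax pair}
We use the following algebraic facts; see \cite{Kos} and \cite[\S\S8.3, 14.3]{Kac}. There exist a simple complex matrix Lie algebra $\fg$, a nondegenerate invariant symmetric form $(\cdot,\cdot)$ on $\fg$, a linear map $h:\R^r\to\fg$ with commutative range, and elements $e_i,f_i\in\fg$, $0\le i\le r$, such that
\begin{gather*}
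[h(\xi),e_i]=(\alpha_i\cdot\xi)e_i,\qquad [h(\xi),f_i]=-(\alpha_i\cdot\xi)f_i,\qquad [e_i,f_j]=\delta_{ij}h(\alpha_i),\\
(h(\xi),h(\xi'))=\xi\cdot\xi',\qquad (e_i,f_j)=\delta_{ij},
\end{gather*}
and the centralizer $\fc$ of $\Lambda=\sum_ie_i$ is a Cartan subalgebra. For \eqref{Tz} these facts are checked directly with $\fg=\mathfrak{sl}_3$, the form $\frac12\tr$, and
\[
h(1)=\operatorname{diag}(1,0,-1),\quad e_0=E_{12}+E_{23},\quad e_1=\sqrt2E_{31},\quad f_i=e_i^T .
\]

We have $\fg=\fc\oplus\fm$, where $\fm=[\Lambda,\fg]=\fc^\perp$, with projections $P_\fc,P_\fm$. After multiplying all $e_i$ by a suitable phase and all $f_i$ by its inverse, we may assume that $\ad\Lambda|_\fm$ has no eigenvalue on the imaginary axis. Define $\pi:\fg\to\mathbb C^r$ by $\xi\cdot\pi\Omega=(h(\xi),\Omega)$. By invariance of the form, and since $h(\alpha_i)=[\Lambda,f_i]\in\fm$,
\begin{equation}\label{pi}
\pi[h(\xi),\Omega]=0,\qquad \pi e_i=\pi f_i=0,\qquad \pi|_\fc=0 .
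\end{equation}

Put $p=u_t+u_x$ and $F=\frac14\sum_i\gamma_ie^{\alpha_i\cdot u}f_i$, and let
\begin{equation}\label{lax}
L=-\tfrac12h(p)+\lambda\Lambda+\lambda^{-1}F,\qquad Z=-\tfrac12h(p)+\lambda\Lambda-\lambda^{-1}F .
\end{equation}
The identities $[h(p),F]=-F_t-F_x$ and $[\Lambda,F]=\frac14h(\nabla V)$ give
\begin{equation}\label{zc}
L_t-Z_x+[L,Z]=-\tfrac12h\big(u_{tt}-u_{xx}+\nabla V(u)\big).
\end{equation}

\subsection{Diagonalization at large spectral parameter}
Fix $\lambda=\kappa\ge1$ and set
\[
y=(\partial_x+\kappa)^{-1}p,\qquad z=\kappa^{-2}F(u).
\]
We write Cauchy data as $\bu=(u,p)$. The phase space $\X$ consists of those $\bu$ for which $u$ and $y$ are continuous. The gauge transformation $e^{-h(y)/2}$ turns $L$ into the continuous function $\kappa(\Lambda+q)$, where
\[
q=e^{\ad h(y)/2}(\Lambda+z)-\Lambda-\tfrac12h(y).
\]
We seek $G=e^{-h(y)/2}e^w$, with $w$ valued in $\fm$, such that $G^{-1}LG-G^{-1}G_x$, which equals
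\begin{equation}\label{d}
d:=\kappa e^{-\ad w}(\Lambda+q)-\int_0^1e^{-s\ad w}w_x\,ds,
\end{equation}
is valued in $\fc$. For small $w$ the equation $P_\fm d=0$ can be solved for $w_x$. It becomes
\begin{equation}\label{ric}
\kappa^{-1}w_x=[\Lambda,w]+\mathcal N(w,q),\qquad \mathcal N(w,q)=P_\fm q+\mathcal O(|w|^2+|w||q|),
\end{equation}
where $\mathcal N$ is analytic and independent of $\kappa$. We also put $S^\pm=\kappa G^{-1}(\Lambda\pm z)G$ and consider, for $\omega$ valued in $\fm$,
\begin{equation}\label{om}
\omega_x=[d,\omega]+P_\fm S^- .
\end{equation}
Equations \eqref{d}--\eqref{om} involve the data only through $y$ and $z$.

\begin{lemma}\label{diag}
There is $\epsilon_0>0$ with the following property. For all continuous periodic $y,z$ with $\sup(|y|+|z|)<\epsilon_0$, equation \eqref{ric} has a unique small periodic solution and \eqref{om} has a unique periodic solution. Both are $\mathcal O(\sup(|y|+|z|))$ and depend smoothly on $(y,z)$ in the supremum norm. The operator $\partial_x-\ad d$ is injective on periodic $\fm$-valued functions.
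\end{lemma}
\begin{proof}
On bounded $\fm$-valued functions, $\mathcal R=(\kappa^{-1}\partial_x-\ad\Lambda)^{-1}$ is convolution with a kernel bounded by $C\kappa e^{-c_0\kappa|x|}$, where $0<c_0\le1$. The equations read
\begin{equation}\label{fix}
w=\mathcal R\,\mathcal N(w,q),\qquad \omega=\mathcal R\big([\kappa^{-1}d-\Lambda,\omega]+\kappa^{-1}P_\fm S^-\big).
\end{equation}
The first is a contraction on a small ball. By \eqref{d} and \eqref{ric}, $\kappa^{-1}d-\Lambda$ is then small, so the second is an affine contraction. This also gives the injectivity. Smoothness follows from the implicit function theorem.
\end{proof}

Let $\U_0\subset\X$ be the open set on which $\sup(|y|+|z|)<\epsilon_0$. Suppose that a smooth solution stays in $\U_0$, and put $M=G^{-1}ZG-G^{-1}G_t$. By \eqref{zc}, $d_t-M_x+[d,M]=0$. Thus $P_\fm M$ lies in the kernel of $\partial_x-\ad d$, and Lemma \ref{diag} gives
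\begin{equation}\label{M}
M\in\fc,\qquad d_t=M_x .
\end{equation}

\subsection{The commuting flows}
To a $\fg$-valued function $\Theta$ we associate the following variation of $(u,p)$:
\[
\mathsf Y(\Theta)=\re\big(\pi(G\Theta G^{-1}),\ 2\kappa\,\pi[\Lambda,G\Theta G^{-1}]\big).
\]
By \eqref{pi}, its first component is $\re\pi(e^{\ad w}\Theta)$. For constant $\zeta\in\fc$ we write $X_\zeta=\mathsf Y(\zeta)=(\nu_\zeta,b_\zeta)$. The letter $D$ denotes differentiation with respect to the Cauchy data.

\begin{proposition}\label{ham}
At smooth points of $\U_0$, $X_\zeta$ is the Hamiltonian vector field of $Q=-2\re\int_\T(\zeta,d)\,dx$, and $DH[X_\zeta]=0$.
\end{proposition}
\begin{proof}
Let $\Pi=G\zeta G^{-1}$ and denote a variation by a dot. Then
\[
\dot d=G^{-1}\dot LG+[d,G^{-1}\dot G]-(G^{-1}\dot G)_x,\qquad \dot L=-\tfrac12h(\dot p)-\kappa^{-1}[h(\dot u),F].
\]
Since $\Pi_x=[L,\Pi]$, we have $2\kappa^{-1}\re\pi[F,\Pi]=2\partial_x\nu_\zeta-b_\zeta$. Therefore
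\[
\dot Q=-2\re\int(\Pi,\dot L)=\int\big((\dot p-\dot u_x)\cdot\nu_\zeta-\dot u\cdot(b_\zeta-\partial_x\nu_\zeta)\big).
\]
As $u_t=p-u_x$, these are Hamilton's equations for $X_\zeta$. By \eqref{M}, $Q$ is conserved, so its Poisson bracket with $H$ vanishes.
\end{proof}

\subsection{The master symmetry}
For $\bu\in\U_0$ define
\begin{equation}\label{theta}
\vartheta=P_\fc S^--\kappa\Lambda,\qquad \theta(x)=\kappa x\Lambda+\int_0^x\vartheta(s)\,ds,\qquad x\in\R .
\end{equation}
Suppose that the solution $u$ exists for $|t|\le\ell$. Let $v$ be the solution on $\R\times[-\ell,\ell]$ of the linear problem
\begin{equation}\label{v}
v_{tt}-v_{xx}+V''(u)v=\nabla V(u),\qquad (v,v_t+v_x)|_{t=0}=\mathsf Y(\theta+\omega).
\end{equation}

\begin{proposition}\label{master}
For $|x|,|t|\le\ell$,
\begin{equation}\label{crude}
|v(x,t)|\le C\kappa\ell\exp\Big(\frac C\kappa\Big|\int_0^tV(u(x+t-s,s))\,ds\Big|\Big).
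\end{equation}
If moreover $\bu(t)\in\U_0$ for all $|t|\le\ell$, then
\begin{equation}\label{vform}
v=\re\pi\big(e^{\ad w}(\theta+\omega)\big),
\end{equation}
where $w$ and $\omega$ are computed from $\bu(t)$, and
\begin{equation}\label{thetat}
\theta(x,t)=\theta(x+t)+\int_0^tP_\fc(S^+-S^-)(x+t-s,s)\,ds .
\end{equation}
In that case $|v(x,t)|\le C\kappa\ell$.
\end{proposition}
\begin{proof}
The hypotheses are open conditions on $\bu$, and all quantities in the conclusions depend continuously on $\bu$. We may therefore assume that $u$ is smooth. Applying $\lambda\partial_\lambda$ to \eqref{zc} gives
\begin{equation}\label{comp}
(\partial_t-\ad Z)(\kappa\Lambda-\kappa^{-1}F)=(\partial_x-\ad L)(\kappa\Lambda+\kappa^{-1}F).
\end{equation}
Hence the system
\begin{equation}\label{Omega}
\Omega_x=[L,\Omega]+\kappa\Lambda-\kappa^{-1}F,\qquad \Omega_t=[Z,\Omega]+\kappa\Lambda+\kappa^{-1}F
\end{equation}
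is compatible. At $t=0$ the function $G(\theta+\omega)G^{-1}$ solves the first equation, by \eqref{om} and \eqref{theta}. Let $\Omega$ be its extension to a solution of \eqref{Omega}. Then
\begin{align}
(\partial_x+\partial_t)\pi\Omega&=2\kappa\,\pi[\Lambda,\Omega]=2\kappa\sum_i\alpha_i(e_i,\Omega),\notag\\
(\partial_x-\partial_t)\Omega&=2\kappa^{-1}([F,\Omega]-F).\label{transport}
\end{align}
Since $(e_i,[F,\Omega]-F)=\frac14\gamma_ie^{\alpha_i\cdot u}(\alpha_i\cdot\pi\Omega-1)$, it follows that $\re\pi\Omega$ solves \eqref{v}, and so equals $v$. Gronwall's inequality applied to \eqref{transport} proves \eqref{crude}.

Now let the solution stay in $\U_0$. Conjugating \eqref{comp} by $G$ yields
\[
(\partial_t-\ad M)S^-=(\partial_x-\ad d)S^+ .
\]
By \eqref{M} this identity splits into its $\fc$ and $\fm$ parts. The first part shows that $\theta$ extends to a function with $\theta_x=P_\fc S^-$ and $\theta_t=P_\fc S^+$, which is \eqref{thetat}. The second shows that the periodic function $\omega_t-[M,\omega]-P_\fm S^+$ lies in the kernel of $\partial_x-\ad d$, and so vanishes. Thus $G(\theta+\omega)G^{-1}$ solves \eqref{Omega} and coincides with $\Omega$.
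\end{proof}

\section{\bf Long-time asymptotics in thermal equilibrium}\label{sec:long}

We work on a circle whose length $\ell$ is a multiple of the time of interest. Fix $0<\epsilon<1/10$, let $\ell$ be large, and put
\begin{equation}\label{param}
\kappa=\ell^{1/2+\epsilon},\qquad \sigma=\frac1{2+4\epsilon},\qquad R=(\log\ell)^{3/4},\qquad \varrho=R\,\ell^{-1/4}.
\end{equation}
We write $a\lesssim b$ if $a\le C\ell^{C'\epsilon}b$, where $C$ is independent of $\ell$ and $C'$ is an absolute constant. Thus
\[
\kappa^\sigma=\ell^{1/4},\qquad 1\le\kappa\varrho^2\lesssim1,\qquad \kappa\varrho\sqrt\ell+\varrho\ell\lesssim\ell^{3/4}.
\]
A quantity is {\it negligible} if it is $\mathcal O(\ell^{-n})$ for every $n$. We fix a smooth function $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{The periodic Gibbs measure}
Equip $\X$ and $\Hh=H^1(\T)\times L^2(\T)$ with the norms
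\begin{gather*}
\|\bu\|_\X=\max\big(R^{-1}\sup|u|,\ \varrho^{-1}\sup|y|\big),\\
\|\bu\|_\Hh^2=\beta\int_\T\big(|p-u_x|^2+|u_x|^2+|u|^2\big)dx .
\end{gather*}
Let $\U\subset\U_0$ be the open unit ball of $\X$. Let $\mu^0_\ell$ be the centered Gaussian measure on $\X$ with Cameron--Martin space $\Hh$, and let $\mu_\ell$ be the probability measure proportional to $\exp(-\beta\int_\T(V(u)-\frac12|u|^2))\,\mu_\ell^0$. The symbols $\E$ and $\|\cdot\|_s$ refer to $\mu_\ell$, and $P_n$ is the projection onto the Fourier modes of index at most $n$ in absolute value.

Set $\Delta=\{|x|+|t|\le\ell/4\}$. With $W$ a primitive of $u_t$, and $I$ ranging over intervals of unit length, put
\[
N(\bu)=1+\sup_I\Big(\|u\|_{C^\sigma(I)}+[W]_{C^\sigma(I)}+\Big(\int_IV(u)\Big)^{1/2}\Big).
\]
Then
\begin{equation}\label{N}
\sup|u|\le N,\qquad \sup|y|\le C\kappa^{-\sigma}N,\qquad \sup V(u)\le CN^{2+1/\sigma}.
\end{equation}
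The second bound follows by integrating by parts in $y(x)=\int_0^\infty e^{-\kappa s}p(x-s)\,ds$. The third holds because $V(u)$ changes by a bounded factor on intervals of length $N^{-1/\sigma}$.

\begin{proposition}\label{gibbs}
Proposition \ref{flow} also holds for $\mu_\ell$. Moreover:
\begin{enumerate}[\rm(a)]
\item The laws of $u|_\Delta$ under $\mu_\ell$ and $\mu$ differ by at most $Ce^{-c\ell}$ in total variation. Each moment of $u(0,0)$ is bounded uniformly in $\ell$.
\item If $A,B\in L^2(\mu)$ depend on the data in two intervals at distance $s$, their covariance is at most $e^{-cs}\|A\|_{L^2(\mu)}\|B\|_{L^2(\mu)}$ in absolute value.
\item We have $\mu_\ell(N>s)\le C\ell e^{-cs^2}$ for $s>0$, and $\int\|\bu\|_\X^2\,d\mu_\ell^0\le C$. For $0<s\le\ell$,
\[
\mu_\ell\Big(\sup_{|t|\le\ell}N(\bu(t))>s\Big)\le\ell^Ce^{-cs^2}.
\]
\item For $|a|\le1$, the processes $u(s,as)$ and $u(s,0)$, $0\le s\le\ell/2$, have the same law. This holds under $\mu_\ell$ and under $\mu$.
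\item For $0\le s\le\beta/2$, $\E\exp(s\int_\T V(u))\le Ce^{Cs\ell}$.
\end{enumerate}
\end{proposition}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

Let $\mathcal G$ and $\mathcal G_0$ be the events that $\bu(t)$ stays in $\U$, respectively in $\U_0$, for $|t|\le\ell$. Apply (c) and \eqref{N} with $s$ a small multiple of $R$, and then of $\ell^{1/4}$. We find that
\begin{equation}\label{events}
\mu_\ell(\mathcal G^c)+\mu_\ell\big(\|\bu\|_\X\ge\tfrac14\big)\ \text{ is negligible},\qquad \mu_\ell(\mathcal G_0^c)\le e^{-c\sqrt\ell}.
\end{equation}
Part (c) also gives $\E e^{C\sup|u|}\lesssim1$ for each fixed $C$.

\subsection{Integration by parts}
By a {\it vector field} we mean a bounded Lipschitz map $Y:\X\to\Hh$. The Hessian of $H$ is
\[
H''\big((a,b),(a,b)\big)=\int_\T\big(|b-a_x|^2+|a_x|^2+a\cdot V''(u)a\big)dx .
\]

\begin{lemma}\label{ibp}
Each vector field $Y$ has a divergence $\delta Y\in L^2(\mu_\ell)$ such that
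\begin{equation}\label{div}
\E\,D\Phi[Y]=\E[\Phi\,\delta Y]
\end{equation}
for all Lipschitz $\Phi:\X\to\R$. If $\Phi$ is also bounded, then $\delta(\Phi Y)=\Phi\,\delta Y-D\Phi[Y]$. Furthermore,
\begin{gather}
\E[\delta Y\,\delta Y']=\E\big[\beta H''(Y,Y')+\tr_\Hh(DY\,DY')\big],\label{iso}\\
\|\delta Y\|_2\lesssim\sup\|Y\|_\Hh+\Lip Y.\label{divcrude}
\end{gather}
Finally, if $\Phi$ is bounded and $C^1$, and $|D\Phi[\eta]|\le m\|\eta\|_\Hh$, then
\begin{equation}\label{BL}
\|\Phi-\E\Phi\|_2\lesssim m .
\end{equation}
\end{lemma}
\begin{proof}
For a bounded linear map $J:\X\to\Hh$, the Hilbert--Schmidt norm on $\Hh$ satisfies
\begin{equation}\label{HS}
\|J\|_{HS}^2=\int\|J\eta\|_\Hh^2\,d\mu_\ell^0(\eta)\le C\|J\|_{\X\to\Hh}^2 .
\end{equation}
Lipschitz maps from $\X$ to $\R$ or $\Hh$ are G\^ateaux differentiable almost everywhere. In view of \eqref{HS}, $Y$ lies in all first order Gaussian Sobolev spaces, and so it has a Gaussian divergence $\delta_0Y$ with finite moments \cite[Chapter 5]{Bog}. If $a$ is the first component of $Y$, then $\delta Y=\delta_0Y+\beta\int(\nabla V(u)-u)\cdot a$ satisfies \eqref{div} and the product rule.

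For smooth cylindrical fields, \eqref{iso} follows from two integrations by parts. It extends by density, since $d\mu_\ell/d\mu_\ell^0$ is bounded and $\sup V(u)$ has all moments. Together with \eqref{HS} it gives \eqref{divcrude}.

On the range of $P_n$, the Brascamp--Lieb inequality \cite{BL} bounds the variance of $\Phi$ under $e^{-\beta H}$ by the mean of $(\beta H'')^{-1}(D\Phi,D\Phi)$. By \eqref{Vbounds} the latter expression is at most $Ce^{C\sup|u|}m^2$. Now let $n\to\infty$. H\"older regularity gives $P_n\bu\to\bu$ in $\X$ almost surely and $\sup|P_nu|\le C_\ell\|u\|_{C^\sigma}$, so dominated convergence under $\mu^0_\ell$ proves \eqref{BL}.
\end{proof}

\subsection{Truncation of the spectral problem}
From now on, the objects of Section \ref{sec:spec} are computed from
\[
\bar y=\psi(|y|/\varrho)\,y,\qquad \bar z=\psi(|u|/R)\,z
\]
in place of $y,z$. They are then defined on all of $\X$, and are unchanged on $\U$.

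Let $c_1=c_0/3$. For a variation $\eta=(\dot u,\dot p)$, with $\dot y=(\partial_x+\kappa)^{-1}\dot p$, define
\[
[\eta]_x=\sup_{x'\in\R}e^{-c_1\kappa|x-x'|}\big(\varrho^{-1}|\dot y(x')|+\kappa^{-1/2}|\dot u(x')|\big).
\]
For a periodic function $g$ put $g^*(x)=\sup_{x'}e^{-c_1\kappa|x-x'|/2}|g(x')|$. Sobolev's inequality on intervals of length $1/\kappa$ gives
\begin{equation}\label{sob}
\|g^*\|_{L^2(\T)}\le C\big(\|g\|_{L^2(\T)}+\kappa^{-1}\|g'\|_{L^2(\T)}\big).
\end{equation}
Since $\kappa^2\|\dot y\|_{L^2}^2+\|\dot y_x\|_{L^2}^2=\|\dot p\|_{L^2}^2$, we have
\begin{equation}\label{loc}
[\eta]_x\le2\|\eta\|_\X,\qquad \int_\T[\eta]_x^2\,dx\le C\kappa^{-1}\|\eta\|_\Hh^2 .
\end{equation}

A $C^2$ map $a:\X\to C(\T)$ which commutes with translations is said to have {\it order $m$} if, on all of $\X$,
\[
|a(x)|\le Cm,\quad |Da(x)[\eta]|\le Cm[\eta]_x,\quad |D^2a(x)[\eta,\eta']|\le Cm[\eta]_x[\eta']_x .
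\]
For such $a$ and deterministic $\varphi$, \eqref{BL} and \eqref{loc} imply
\begin{equation}\label{var}
\Big\|\int_\T\varphi\,(a-\E a)\,dx\Big\|_2\lesssim m\kappa^{-1/2}\|\varphi\|_{L^2(\T)} .
\end{equation}

\begin{lemma}\label{orders}
The functions $w,\omega$ have order $\varrho$, and $\vartheta$ has order $\kappa\varrho^2$. If $(a,b)$ denotes $\mathsf Y(\omega)$, or $X_\zeta$ with $\zeta$ fixed, then $a$ has order $\varrho$, while $a_x$ and $b$ have order $\kappa\varrho$.
\end{lemma}
\begin{proof}
Clearly $\bar y$ has order $\varrho$, and $\bar z$ has order $\kappa^{-1}e^{CR}\le C\varrho^2$. A smooth function vanishing to order $j\in\{1,2\}$ at the origin maps quantities of order $\varrho$ to quantities of order $\varrho^j$. So $q$ has order $\varrho$.

The weights $[\eta]_x$ and $[\eta]_x[\eta']_x$ change by a factor at most $e^{2c_1\kappa|x-x'|}$ between $x$ and $x'$. Hence $\mathcal R$ is uniformly bounded in the corresponding weighted supremum norms. Differentiate the first equation in \eqref{fix} once and twice. The terms containing the highest derivative of $w$ on the right are absorbed, because $\partial_w\mathcal N=\mathcal O(\varrho)$. Thus $w$ has order $\varrho$. So do $\kappa^{-1}w_x$, $\kappa^{-1}d-\Lambda$ and $\kappa^{-1}P_\fm S^-$, and the same argument applies to $\omega$ and $\kappa^{-1}\omega_x$.

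The part of $G^{-1}\Lambda G$ which is linear in $(w,\bar y)$ belongs to $[\Lambda,\fg]=\fm$. This gives the order of $\vartheta$. The last assertion follows from $\pi\zeta=0$ and $[\Lambda,\zeta]=0$.
\end{proof}

Scalar functions multiply both components of a vector field. By Lemma \ref{orders} and \eqref{divcrude}, if $X$ is $X_\zeta$ or $\mathsf Y(\omega)$, and if $g(x;\bu)$ and $g_x(x;\bu)$ are bounded by $m$ and $m$-Lipschitz in $\bu$, then
\begin{equation}\label{mult}
\|\delta(gX)\|_2\lesssim m\kappa\varrho\sqrt\ell\lesssim m\ell^{3/4}.
\end{equation}

\subsection{The divergence of the master symmetry}
The function $\theta$ has size $\kappa\ell$, so \eqref{mult} is far too weak to treat $\mathsf Y(\theta)$. The next lemma shows that for $X_\zeta$ only the derivative of the multiplier matters.

\begin{lemma}\label{IMS}
For fixed $\zeta\in\fc$, $\|\delta X_\zeta\|_2$ is negligible. For every deterministic real $\phi\in C^2(\T)$,
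\[
\|\delta(\phi X_\zeta)\|_2\lesssim\varrho\|\phi'\|_{H^1(\T)}+\ell^{-10}\|\phi\|_{C^1}.
\]
\end{lemma}
\begin{proof}
Write $X=X_\zeta=(\nu,b)$ and $X^n(\bu)=P_nX(P_n\bu)$. This field is cylindrical, so
\[
\delta X^n=\beta\,DH(\bu)[X^n]-\tr DX^n .
\]
Suppose that $P_n\bu\in\U$. By Proposition \ref{ham}, $X^n$ is locally a finite-dimensional Hamiltonian field, so the trace vanishes. Subtracting $DH(P_n\bu)[X(P_n\bu)]=0$, we obtain
\[
\delta X^n=\beta\int_\T\big(P_n\nabla V(u)-\nabla V(P_nu)\big)\cdot\nu(P_n\bu)\,dx .
\]
Hence $\delta X^n\to0$ almost surely on $\U$. The sequence $\delta X^n$ is bounded in $L^2$ by \eqref{iso}, because $\|DX^n\|_{HS}\le\sup\|DX\|_{HS}$. By \eqref{div} it converges weakly to $\delta X$. Therefore $\delta X=0$ on $\U$. With $\Gamma_0=\psi(4\|\bu\|_\X)$ this gives
\[
\delta X=\delta((1-\Gamma_0)X)-D\Gamma_0[X].
\]
The field $(1-\Gamma_0)X$, its derivative, and $D\Gamma_0[X]$ are polynomially bounded in $\ell$ and vanish for $\|\bu\|_\X<\frac14$. The first assertion now follows from \eqref{iso} and \eqref{events}.

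Next apply \eqref{iso} to the pairs $(\phi X,\phi X)$ and $(\phi^2X,X)$, and subtract. The result is an analogue of the IMS localization formula \cite{CFKS}:
\begin{equation}\label{imsf}
\|\delta(\phi X)\|_2^2=\E[\delta(\phi^2X)\,\delta X]+2\beta\,\E\int\phi'^2|\nu|^2+\tfrac12\E\tr\big([\phi,DX]^2\big).
\end{equation}
By \eqref{mult} and the first assertion, the first term is a negligible multiple of $\|\phi\|_{C^1}^2$. The second is at most $C\varrho^2\|\phi'\|_{L^2}^2$.

To estimate the third, fix $x$ and $\eta$ with $\|\eta\|_\X\le1$, and put $\phi^x=\phi(x)-\phi$. The identity
\[
(\partial+\kappa)^{-1}(\phi^x\dot p)=\phi^x\dot y+(\partial+\kappa)^{-1}(\phi'\dot y)
\]
shows that $[\phi^x\eta]_x\le C\kappa^{-1}(\phi')^*(x)$. At the point $x$, the two components of $[\phi,DX]\eta$ and the derivative of the first component equal
\[
D\nu(x)[\phi^x\eta],\qquad Db(x)[\phi^x\eta],\qquad D\nu_x(x)[\phi^x\eta]+\phi'(x)D\nu(x)[\eta].
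\]
By Lemma \ref{orders} each is at most $C\varrho(\phi')^*(x)$. Thus \eqref{HS} and \eqref{sob} give $\|[\phi,DX]\|_{HS}\le C\varrho\|\phi'\|_{H^1}$, as required.
\end{proof}

Let $\chi$ be supported in $|x|<\ell/3$ and equal to $1$ for $|x|\le\ell/4$, with $|\chi^{(j)}|\le C_j\ell^{-j}$. Then
\[
Y=\chi\,\mathsf Y(\theta+\omega),
\]
extended periodically, is a vector field. The following is our main estimate.

\begin{proposition}\label{key}
We have $\|\delta Y\|_2\lesssim\ell^{3/4}$.
\end{proposition}
\begin{proof}
Write $\vartheta=\sum_\zeta\vartheta_\zeta\zeta$ in a fixed basis of $\fc$ over $\R$. Let $\tau$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and put
\[
\phi_s(x)=\chi(x)\big(\tau(x-s)-1_{s<0}\big),\qquad g_\zeta(x)=\int_\R\vartheta_\zeta(s)\big(1_{s<x}-\tau(x-s)\big)ds .
\]
By \eqref{theta},
\[
Y=\kappa x\chi X_\Lambda+\chi\mathsf Y(\omega)+\sum_\zeta\chi g_\zeta X_\zeta+\sum_\zeta\int_{-\ell/2}^{\ell/2}\vartheta_\zeta(s)\,\phi_sX_\zeta\,ds .
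\]
By Lemma \ref{IMS}, the divergence of the first term has norm $\lesssim\varrho\kappa\sqrt\ell\lesssim\ell^{3/4}$. The next two terms are covered by \eqref{mult} with $m\lesssim1$, since $\vartheta$ has order $\kappa\varrho^2\lesssim1$.

A summand of the last term has divergence $I_1-I_2$, where
\[
I_1=\int_{-\ell/2}^{\ell/2}\vartheta_\zeta(s)\,\delta(\phi_sX_\zeta)\,ds,\qquad I_2=\int_{-\ell/2}^{\ell/2}D\vartheta_\zeta(s)[\phi_sX_\zeta]\,ds .
\]
As $\|\phi_s'\|_{H^1}\le C$, Lemma \ref{IMS} gives $\|I_1\|_2\lesssim\varrho\ell\lesssim\ell^{3/4}$. A divergence has mean zero, so $|\E I_2|=|\E I_1|\lesssim\ell^{3/4}$. Finally, Lemma \ref{orders} implies $[\phi_sX_\zeta]_s\le C$ and $[\phi_sDX_\zeta\eta]_s\le C[\eta]_s$. Hence, by \eqref{loc},
\[
|DI_2[\eta]|\lesssim\int_\T[\eta]_s\,ds\lesssim\ell^{1/4}\|\eta\|_\Hh,
\]
and \eqref{BL} yields $\|I_2-\E I_2\|_2\lesssim\ell^{1/4}$.
\end{proof}

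\subsection{The approximate Lorentz boost}
We now identify the solution $v$ of \eqref{v} at later times. Set
\[
\zeta_*=\kappa\Lambda+\E\vartheta(0),\qquad \Er=2\nu_{\zeta_*}+p .
\]
Evaluating on $\bu(t)$, we regard $\nu_{\zeta_*}$ and $\Er$ as stationary random distributions in space-time.

\begin{lemma}\label{shape}
If $\varphi\in C^1(\T)$ is supported in an interval of unit length, then
\begin{equation}\label{Esmall}
\Big\|\int\varphi\cdot\Er\,dx\Big\|_2\lesssim\ell^{-1/4}\|\varphi\|_{C^1}.
\end{equation}
Moreover $1_\U\sup_\Delta|v|\in L^2(\mu_\ell)$, and for $(x,t)\in\Delta$,
\begin{equation}\label{vshape}
\big\|1_\U\,v(x,t)-(x+t)\nu_{\zeta_*}(x,t)\big\|_2\lesssim\ell^{1/4}.
\end{equation}
\end{lemma}
\begin{proof}
Up to terms of order $\varrho^2$ we have $\nu_\Lambda=\re\pi[w,\Lambda]$. Apply $\pi$ to \eqref{ric} and use $\pi P_\fm q=-\bar y/2$ and $p=y_x+\kappa y$. This gives
\[
\Er=\partial_x(y-2\re\pi w)+\kappa(y-\bar y)+2\nu_{\E\vartheta(0)}+a,
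\]
where $a$ has order $\kappa\varrho^2$. Normalize $\|\varphi\|_{C^1}=1$. Tested against $\varphi$, the first three terms are $\lesssim\varrho$ in $L^2$, and the last has standard deviation $\lesssim\kappa^{-1/2}$ by \eqref{var}. The mean of $\Er$ is negligible, because $\E p=0$ and $\E\nu_\zeta(0)=\E[u(0)\,\delta X_\zeta]$ by \eqref{div}. This proves \eqref{Esmall}.

On $\mathcal G$ we have $|S^+-S^-|\le C\kappa^{-1}e^{CR}$, so $|\theta(x,t)-\theta(x+t)|\lesssim\ell^{1/2}$ by \eqref{thetat}. Also $\|\theta(x+t)-(x+t)\zeta_*\|_2\lesssim\ell^{1/4}$ by \eqref{var}. Since $|\nu_\zeta|\le C\varrho|\zeta|$ and $|\omega|\le C\varrho$, formula \eqref{vform} bounds the contribution of $\mathcal G$ to \eqref{vshape} as claimed.

On $\mathcal G^c$ the term $(x+t)\nu_{\zeta_*}$ contributes negligibly, by \eqref{events}. For initial data in $\U$ we may apply Proposition \ref{master} with the untruncated objects. It gives $|v|\le C\kappa\ell$ on $\U\cap\mathcal G_0$, so $\mathcal G_0\setminus\mathcal G$ also contributes negligibly. Finally, \eqref{crude} and Proposition \ref{gibbs}(d),(e) give
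\[
\|1_\U\,v(x,t)\|_4\le C\kappa\ell\,e^{C\ell/\kappa}=C\kappa\ell\,e^{C\ell^{1/2-\epsilon}} .
\]
As $\mu_\ell(\mathcal G_0^c)\le e^{-c\sqrt\ell}$, H\"older's inequality completes the proof of \eqref{vshape}. The same $L^4$ bound gives the integrability of the supremum, because Duhamel's formula implies $\sup_\Delta|v|\le C_\ell+C\iint_\Delta V(u)(1+|v|)$.
\end{proof}

For an observable \eqref{obs} and a distribution $k$, put $A'[k]=\sum_j\partial_j\Phi\;k(\varphi_j)$. In particular $\partial_xA=A'[u_x]$ and $\partial_tA=A'[u_t]$ are observables. We say that $A$ is supported in $\Delta$ if all $\varphi_j$ are.

\begin{proposition}\label{boost}
There are a random variable $\Sigma$ with $\|\Sigma\|_2\lesssim\ell^{3/4}$ and a random continuous function $k$ on $\Delta$ such that
\begin{equation}\label{ward}
\E\,A'[k]=\E[A\Sigma]
\end{equation}
for all observables supported in $\Delta$, and
\begin{equation}\label{k}
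k=t(u_x+\Er_1)+x(u_t+\Er_2)+\Er_0 .
\end{equation}
Here $\sup_\Delta\|\Er_0(x,t)\|_2\lesssim\ell^{1/4}$, while $\Er_1,\Er_2$ are translation covariant functions of $\bu(t)$ satisfying \eqref{Esmall}.
\end{proposition}
\begin{proof}
The reflection $x\mapsto-x$ preserves the equation and $\mu_\ell$. Conjugating our construction by it, we obtain $\tilde Y,\tilde v,\tilde\Er,\tilde\Gamma_0$ from $Y,v,\Er,\Gamma_0$. Set
\[
K=\Gamma_0\tilde\Gamma_0(\tilde Y-Y),\qquad k=\Gamma_0\tilde\Gamma_0(\tilde v-v),\qquad \Sigma=\delta K .
\]
The bound on $\Sigma$ follows from Proposition \ref{key}, the product rule and \eqref{events}. By Lemma \ref{shape} and \eqref{events}, up to an error $\lesssim\ell^{1/4}$ in $L^2$,
\[
2k=(t-x)(\tilde\Er-u_t+u_x)-(t+x)(\Er-u_t-u_x).
\]
This is \eqref{k} with $\Er_1=\frac12(\tilde\Er-\Er)$ and $\Er_2=-\frac12(\tilde\Er+\Er)$.

The sources in the equations for $v$ and $\tilde v$ cancel, so $k$ solves the linearized equation. By finite speed of propagation, $k$ is the derivative of $u|_\Delta$ with respect to the data in the direction $K$. Consider $\psi(n^{-1}\sup_\Delta|u|)A$, defined to be zero when the solution does not exist on $\Delta$. By Gronwall's inequality this is a bounded Lipschitz function on $\X$. Apply \eqref{div} to it and to $K$. The derivative of the cutoff contributes at most $Cn^{-1}\E[|A|\sup_\Delta|k|]$, and this expectation is finite by Lemma \ref{shape}. Letting $n\to\infty$ gives \eqref{ward}.
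\end{proof}

Fix an observable $A$. By \eqref{k} and H\"older's inequality, whenever $A_{x,t}$ is supported in $\Delta$,
\begin{equation}\label{expand}
\big\|(A_{x,t})'[k]-t(\partial_xA+A'[\Er_1])_{x,t}-x(\partial_tA+A'[\Er_2])_{x,t}\big\|_{3/2}\lesssim\ell^{1/4}.
\end{equation}
Also $\|A'[\Er_j]\|_{3/2}\lesssim\ell^{-1/4}$ for $j=1,2$, and the same holds in $L^2$ if $A$ is bounded. Apply \eqref{ward} to a product of translates of fixed observables $A^j$, and pass from $\mu_\ell$ to $\mu$ by Proposition \ref{gibbs}(a). We obtain an approximate Lorentz invariance of the correlation functions on the line:
\begin{equation}\label{lorentz}
\Big|\sum_j(t_j\partial_{x_j}+x_j\partial_{t_j})\,\E_\mu\prod_iA^i_{x_i,t_i}\Big|\lesssim\ell^{3/4}\qquad\text{if all }\ |x_j|+|t_j|\le\ell/5 .
\end{equation}

\subsection{Proof of Theorem \ref{decay}}\label{pf1}
The variable $A_{x,t}$ depends only on the data in $[x-|t|-C,x+|t|+C]$. Proposition \ref{gibbs}(b) therefore gives the estimate in Sector I, in fact for all real $t$ with $|t|$ in place of $t$.

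Let $t$ be large and $|x|<t$. Put $a=x/t$, $\ell=20t$ and $g(s)=\mathcal C(x+s,t+as)$. The first derivatives of $\mathcal C$ are bounded, so \eqref{lorentz} implies
\begin{equation}\label{gprime}
|g'(s)|\lesssim t^{-1/4},\qquad |s|\le t^{3/4}.
\end{equation}
For $1\le s_0\le t^{3/4}$ let $\bar A=s_0^{-1}\int_0^{s_0}A_{s,as}\,ds$, and define $\bar B$ in the same way. The mean of $g(s-s')$ over $[0,s_0]^2$ is the covariance of $\bar A_{x,t}$ and $\bar B$. By the estimate in Sector I, both have variance at most $C/((1-|a|)s_0)$. Hence
\[
|\mathcal C(x,t)|\lesssim s_0t^{-1/4}+\frac1{(1-|a|)s_0}.
\]
Choose $s_0=(1-|a|)^{-1/2}t^{1/8}$; if this exceeds $t^{3/4}$, the desired bound is trivial. Since $\epsilon$ in \eqref{param} is arbitrary, this proves the estimate in Sector II.

If $A$ and $B$ are linear, then Minkowski's inequality and Proposition \ref{gibbs}(b),(d) bound the two variances by $C/s_0$, uniformly for $|a|\le1$. We then take $s_0=t^{1/8}$. The same argument applies for $t\le|x|\le t+\sqrt t$, where \eqref{gprime} holds with $a=\operatorname{sgn}x$. Larger $|x|$ are covered by Sector I. \qed

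\subsection{Proof of Theorem \ref{mixing}}\label{pf2}
(1) By approximation it suffices to treat bounded observables. We use induction on $m$, the case $m=0$ being trivial. After reordering, translating and passing to a subsequence, we may assume that $0=t_0<\dots<t_m$ and $t_j/t_m\to a_j$. By the induction hypothesis we may also assume that $\E_\mu A^m=0$. Put
\[
g(s)=\E_\mu\prod_{j=0}^mA^j_{st_j/t_m,\,t_j}.
\]
By \eqref{lorentz} with $\ell=20t_m$ and small $\epsilon$, $g'\to0$ uniformly on bounded intervals. So for fixed $s_0$, $g(0)$ differs by $o(1)$ from the mean of $g$ over $[0,s_0]$. The factor $A^0$ does not depend on $s$. Remove it by the Cauchy--Schwarz inequality, and apply the induction hypothesis to the $m$ observables $A^j_{sa_j,0}A^j_{s'a_j,0}$, $1\le j\le m$. We obtain
\[
\limsup|g(0)|^2\le\frac C{s_0^2}\int_0^{s_0}\!\!\int_0^{s_0}\prod_{j=1}^m\big|\E_\mu[A^j_{sa_j,0}A^j_{s'a_j,0}]\big|\,ds\,ds' .
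\]
Since $a_m=1$, the last factor is at most $Ce^{-c|s-s'|}$. The right side is thus $\mathcal O(1/s_0)$, and $s_0$ is arbitrary.

(2) Let $A$ be a bounded observable and $B=\partial_xA$. A function orthogonal to all such $B$ is invariant under space translations, hence constant by Proposition \ref{gibbs}(b). So it suffices to show that the measure $\rho$ defined by
\[
\hat\rho(t)=\int e^{i\xi t}\,d\rho(\xi)=\E_\mu[B_{0,t}B]
\]
is absolutely continuous.

Let $T$ be large and $\ell=20T$. Apply \eqref{ward} and \eqref{expand} to $A_{0,t}B$, and use Proposition \ref{gibbs}(a). For $|t|\le2T$ this gives
\[
t\hat\rho(t)=\E[A_{0,t}\,\Sigma B]-t\,\E\big[(A'[\Er_1])_{0,t}B\big]+e(t),\qquad |e(t)|\lesssim T^{1/4}.
\]
By the spectral theorem for the flow on the circle, the two expectations are Fourier transforms of complex measures $\rho_1,\rho_2$. Their total variations are at most
\[
\|A\|_2\|\Sigma B\|_2\lesssim T^{3/4}\qquad\text{and}\qquad \|A'[\Er_1]\|_2\|B\|_2\lesssim T^{-1/4}.
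\]
Let $\phi$ be smooth and supported in $\frac12\le|t|\le2$, with $\sum_{j\in\mathbb Z}\phi(2^{-j}t)=1$ for $t\ne0$, and let $\phi_1(t)=\phi(t)/t$. Then
\[
\phi(t/T)\hat\rho(t)=T^{-1}\phi_1(t/T)\hat\rho_1(t)-\phi(t/T)\hat\rho_2(t)+T^{-1}\phi_1(t/T)e(t).
\]
The inverse Fourier transforms of the first two terms have $L^1(\R)$ norm $\lesssim T^{-1/4}$. By Plancherel's theorem, that of the third has $L^2(\R)$ norm $\lesssim T^{-1/4}$. For small $\epsilon$ these bounds are summable over large dyadic $T$. The remaining part of $\hat\rho$ is bounded and compactly supported. Therefore $\rho$ has a density in $L^1(\R)+L^2(\R)$. \qed

\appendix

\section{\bf The Gibbs measure}\label{app}

We prove Propositions \ref{flow} and \ref{gibbs}.

\subsection{Estimates at a fixed time}
Let $\mathsf K_s$ be the kernel of $e^{-s(\mathsf H-\mathsf e_0)}$. By \eqref{Vbounds} this operator is of trace class and $\mathsf H$ has a spectral gap. For $s\ge1$ the kernels are uniformly bounded, and
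\[
\|\mathsf K_s-\Psi_0\otimes\Psi_0\|_{L^2}+|\tr\mathsf K_s-1|\le Ce^{-cs}.
\]
The gap and the Markov property give (b). By the Feynman--Kac formula, the law of $u|_{[0,s]}$ under $\mu_\ell$ is given by \eqref{FK} with $\Psi_0\otimes\Psi_0$ replaced by $\mathsf K_{\ell-s}/\tr\mathsf K_\ell$. For $s=\ell/2$ the total variation distance between the two laws is therefore at most
\[
\iint\mathsf K_s\,\big|\mathsf K_s/\tr\mathsf K_\ell-\Psi_0\otimes\Psi_0\big|\le Ce^{-c\ell}.
\]
Since the data on $[-\ell/4,\ell/4]$ determine $u|_\Delta$, this is the first part of (a).

For $s=2$, the same formula and \eqref{Vbounds} bound the law of $u|_{[0,2]}$ by $Ce^{-\frac\beta2\int_0^2V(u)}$ times a fixed Gaussian measure carried by $C^\sigma$. Fernique's theorem now gives the moment bounds in (a), and with a union bound it gives the first estimate in (c). The H\"older norms satisfy the same estimate under $\mu^0_\ell$. Hence $\int\|\bu\|_\X^2d\mu_\ell^0\le CR^{-2}\log\ell\le C$.

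Finally, $\mathsf H-sV\ge(1-s/\beta)\mathsf H$ for $0\le s\le\beta/2$. The min-max principle yields (e):
\[
\E\exp\Big(s\int_\T V(u)\Big)=\frac{\tr e^{-\ell(\mathsf H-sV)}}{\tr e^{-\ell\mathsf H}}\le Ce^{s\ell\mathsf e_0/\beta}.
\]

\subsection{Construction of the flow}
Fix $\ell$ and $T$. Let $u^n$ solve $u^n_{tt}-u^n_{xx}+P_n\nabla V(u^n)=0$ with data $P_n\bu$. It is global by conservation of energy. By Liouville's theorem it is stationary when $\bu$ has density proportional to $\exp(-\beta\int(V(P_nu)-\frac12|P_nu|^2))$ with respect to $\mu_\ell^0$. These densities are uniformly bounded and converge to that of $\mu_\ell$.

The free waves with data $P_n\bu$ converge uniformly for $|t|\le T$, almost surely. The Duhamel term is bounded in $H^1$ by $C\int_{-T}^T\|\nabla V(u^n)\|_{L^2}dt$, whose mean is bounded uniformly in $n$ by stationarity. Hence $\liminf_n\sup_{|t|\le T}\|u^n\|_\infty<\infty$ almost surely. The norm of $1-P_n:H^1\to L^\infty$ tends to zero. Gronwall's inequality therefore shows that a bounded subsequence converges uniformly to a solution, and then that the whole sequence does. Stationarity passes to the limit.

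This proves Proposition \ref{flow} for $\mu_\ell$. The statement for $\mu$ follows from the total variation estimate above by letting $\ell\to\infty$.

\subsection{Estimates in space-time}
Suppose that $N(\bu(t_0))\le s\le\ell$ and $|t-t_0|\le\ell^{-10}$. The free evolution changes $u$ by at most $Cs\ell^{-10\sigma}$, and it increases the H\"older norms by at most a constant factor. As long as $|u(t)-u(t_0)|\le1$, the Duhamel term and its first derivatives are at most $C\ell^{-10}s^{2+1/\sigma}$, by \eqref{N}. Both bounds tend to zero as $\ell\to\infty$, so a continuity argument gives $N(\bu(t))\le Cs$. A union bound over $t_0\in\ell^{-10}\mathbb Z\cap[-\ell,\ell]$ completes the proof of (c).

To prove (d), fix distinct $x_1,\dots,x_m\in[0,\ell/2]$, and consider the open convex set of times such that $|t_i-t_j|<|x_i-x_j|$ for $i\ne j$. At time $t_j$, reverse the sign of $u_t$ on $[x_j-s,x_j+s]$. This operation preserves the Gibbs measure. If $s$ is small, it leaves $u(x_i,t_i)$ unchanged for $i\ne j$, and it exchanges $u(x_j,t_j+s)$ with $u(x_j,t_j-s)$. The joint law of the $u(x_i,t_i)$ is therefore locally constant in each $t_j$, and so equals its value at $t_1=\dots=t_m=0$. This proves (d) for $|a|<1$, and the case $|a|=1$ follows by continuity. \qed

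\end{document}
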